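\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\nn}{\mathsf n}
\newcommand{\nmin}{\underline{\mathsf n}}
\newcommand{\nmax}{\overline{\mathsf n}}
\newcommand{\Veff}{V_{\mathrm{eff}}}
\newcommand{\Nout}{N_{\mathrm{out}}}
\newcommand{\Ls}{\Lambda^{\mathrm{soft}}}
\newcommand{\dd}{[\cdot,\cdot]}

\begin{document}

\title[Powers of characteristic polynomials in $\beta$-ensembles]{Universal asymptotics for products of powers of characteristic polynomials in $\beta$-ensembles}
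\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Desrosiers and Liu computed the scaling limits of averaged products of characteristic polynomials in the classical $\beta$-ensembles and predicted that they are universal. We prove this for every $\beta>0$ and every regular one-cut analytic potential, in the bulk and at the soft and hard edges. In the bulk and at the soft edge we allow arbitrary complex powers, in the whole range of integrability and at several places of the spectrum at once. This gives the Fisher--Hartwig formula on the real line for all $\beta$, with arbitrary root and jump singularities, explicit constants and the Basor--Tracy sum over representations. As a corollary, the $k$-point correlation functions converge locally uniformly for all $\beta>0$. The proofs combine a deformation of the contour of integration with the transfer of single particles across a singularity.
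\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{$\beta$-Ensembles with a general potential}
Fix $\beta>0$. We write $\langle\cdot\rangle$ for the expectation with respect to the density
\begin{equation}\label{density}
\frac1{Z_N}\prod_{i=1}^Ne^{-\beta NV(x_i)/2}\prod_{i<j}|x_i-x_j|^\beta,\qquad x_i\in\R .
\end{equation}
The potential is \emph{regular one-cut} in the following sense. It is real and continuous, and $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$. Its equilibrium measure $\mu$ is supported on $[-1,1]$, near which $V$ is analytic, and has density
\[
\rho(x)=\tfrac1\pi\, r(x)\sqrt{1-x^2},\qquad r\text{ analytic and positive on }[-1,1].
\]
Finally, with $U(x)=\int\log|x-y|\,d\mu(y)$, the function $\Veff=V-2U$ vanishes on $[-1,1]$ and is positive elsewhere. This fixes the additive constant in $V$. The Hermite ensemble has $V=2x^2+\mathrm{const}$ and $r=2$. We put
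\[
P_N(z)=\prod_{i}(z-x_i),\qquad M=\sum_i\delta_{x_i}-N\mu,\qquad c_\beta=\frac1\beta-\frac12 .
\]

In the Hermite case the rescaled eigenvalues converge to the $\mathrm{Sine}_\beta$ process in the bulk \cite{VV} and to the $\mathrm{Airy}_\beta$ process at the edge \cite{RRV}. These limits are universal \cite{BEY,BEY2,Sh,BFG,BH}. Convergence in law does not determine the moments of $P_N$, however, because they are carried by configurations whose probability tends to zero.

\subsection{Powers of characteristic polynomials}
Desrosiers and Liu \cite{DL} found the scaling limits of
\begin{equation}\label{phipoly}
\varphi_N=\Big\langle\prod_{k=1}^ne^{-NV(z_k)/2}P_N(z_k)\Big\rangle
\end{equation}
in the Hermite, Laguerre and Jacobi ensembles, and deduced the limiting correlation functions for even $\beta$. They suggested that the same limits hold for general $V$. Their method rests on dualities that require a classical weight and integer powers. Shen and Forrester \cite{SF} added error estimates for even moments.

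For $\beta=2$ much more is known. Universality of \eqref{phipoly} is treated in \cite{StF,BC}. Non-integer powers lead to Hankel determinants with Fisher--Hartwig singularities \cite{Kr,Ch}. For arbitrary jumps one must sum over several representations of the weight, as conjectured by Basor and Tracy \cite{BT} and proved for Toeplitz determinants in \cite{DIK}.

For general $\beta$, Forrester and Frankel \cite{FF} conjectured a Fisher--Hartwig formula on the circle. Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} have recently proved it, with a rate, for root exponents greater than $-1$, for real exponential weights of the argument, and for oscillating jumps in a neighbourhood of zero. Assiotis and Najnudel \cite{AN} used the circular ensemble to express all correlation functions of $\mathrm{Sine}_\beta$. Both works depend on the independence of the Verblunsky coefficients. On the line, Lambert and Paquette \cite{LP} described the law of $P_N$ in the bulk of the Hermite ensemble. They conjectured that its normalized fractional moments converge, with the circular constant.

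\subsection{Main results}
The special functions and constants are listed in the appendix. The microscopic scales at the edge $1$ and at a bulk point $E$ are
\[
\ell_0=\big(\sqrt2\,r(1)N\big)^{-2/3},\qquad \ell(E)=\big(N\rho(E)\big)^{-1}.
\]
The first three theorems establish the universality proposed in \cite{DL}. In them $s\in\R^n$.

\begin{theorem}[Soft edge universality]\label{thsoft}
If $z_k=1+\ell_0s_k$, then
\[
\Big(\frac{r(1)N}2\Big)^{-\frac{n(n-1)}{3\beta}-\frac n6}\Big(\frac{r(1)}{r_*}\Big)^{-nc_\beta}\varphi_N\longrightarrow\frac{(2\pi)^n}{\Gamma_{4/\beta,n}}\,\mathrm{Ai}^{(\beta/2)}(s).
\]
\end{theorem}

\begin{theorem}[Bulk universality]\label{thbulk}
If $E\in(-1,1)$ and $z_k=E+\ell(E)s_k$, then
\[
\varphi_N=\sum_{p:\,|2p-n|\le1}\cG_{N,p}\Big(C_\beta(p,n-p)\,e^{-i\pi\sum s_k}\,{}_1F_1^{(\beta/2)}\big(\tfrac{2(n-p)}\beta;\tfrac{2n}\beta;2i\pi s\big)+o(1)\Big).
\]
Here $\cG_{N,p}$ is \eqref{defG} for $g=0$ and one bulk point with $\alpha^+=p$, $\alpha^-=n-p$. For $n=2p$ it equals $(\pi N\rho(E))^{2p^2/\beta}(2\pi\rho(E)/r_*)^{2pc_\beta}$.
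\end{theorem}

For the hard edge, restrict \eqref{density} to $x_i>-1$ and multiply it by $\prod_i(1+x_i)^\lambda$, with $\lambda>-1$. The assumptions on $V$ are now made on $[-1,\infty)$, and it is $(1+x)r(x)$ that is analytic and positive on $[-1,1]$. Let $r_-$ be the value of this function at $-1$.

\begin{theorem}[Hard edge universality]\label{thhard}
With $\ell=(\sqrt2\,r_-N)^{-2}$,
\[
\frac{\langle\prod_{k=1}^nP_N(-1+\ell s_k)\rangle}{\langle P_N(-1)^n\rangle}\longrightarrow{}_0F_1^{(\beta/2)}\big(2(\lambda+n)/\beta;-s\big).
\]
\end{theorem}

Theorems \ref{thsoft} and \ref{thbulk} come from our main result, which allows any exponents. A \emph{cluster} $\cC$ is a finite family of triples $(s_k,\varepsilon_k,\alpha_k)$ with $s_k,\alpha_k\in\mathbb C$, $\varepsilon_k=\pm1$ and $\varepsilon_k\Im s_k\ge0$. We require its \emph{profile} $\omega(s)=\prod_k|s_k-s|^{\Re\alpha_k}$ to be locally integrable on $\R$; otherwise the average below does not exist. Put
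\[
\alpha^\pm=\sum_{\varepsilon_k=\pm1}\alpha_k,\qquad \nu=\alpha^+-\alpha^- .
\]
Take clusters $\cC_1,\dots,\cC_J$ at distinct points $E_1,\dots,E_J\in(-1,1)$, and a possibly empty cluster $\cC_0$ at $E_0=1$. Let $\ell_j=\ell(E_j)$ for $j\ge1$, and $z_k=E_j+\ell_js_k$ for $k\in\cC_j$. Let $g:\R\to\mathbb C$ be continuous, analytic near $[-1,1]$, with $\Re g(x)\le C\log(2+|x|)$. We extend \eqref{phipoly} to
\begin{equation}\label{phigen}
\varphi_N=\Big\langle e^{M(g)}\prod_k\Big(e^{-\alpha_kNV(z_k)/2}\prod_{i=1}^N(z_k+i0\varepsilon_k-x_i)^{\alpha_k}\Big)\Big\rangle ,
\end{equation}
with principal branches. For $\kappa\in\mathbb Z$, let $\cC^{[\kappa]}$ be $\cC$ with the triples $(0,+1,\kappa)$ and $(0,-1,-\kappa)$ added. This changes $\nu$ to $\nu+2\kappa$ and leaves \eqref{phigen} unchanged. For $\kappa\in\mathbb Z^J$, let $\cG_N^{[\kappa]}$ be the explicit factor \eqref{defG} for the clusters $\cC_0$ and $\cC_j^{[\kappa_j]}$.

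\begin{theorem}[Arbitrary exponents]\label{thmain}
There are functions $\Lambda$ and $\Ls$ of a cluster, depending only on $\beta$, such that
\[
\varphi_N=\sum_\kappa\cG_N^{[\kappa]}\Big(\Ls(\cC_0)\prod_{j=1}^J\Lambda\big(\cC_j^{[\kappa_j]}\big)+o(1)\Big).
\]
The sum is over those $\kappa\in\mathbb Z^J$ for which $|\Re\nu_j+2\kappa_j|\le1$ for all $j\geq1$. The error is uniform for $(E_j)$ in compact sets of distinct bulk points, and for $(s_k)$ in compact sets on which the profiles are bounded in $L^q_{\mathrm{loc}}$ for some $q>1$. On such sets $\Lambda$ and $\Ls$ are continuous.
\end{theorem}

When the points of a bulk cluster coincide, $\Lambda$ is explicit.

\begin{coro}[Fisher--Hartwig formula]\label{corFH}
Let $a_j,\nu_j\in\mathbb C$ with $\Re a_j>-1$, and put $\alpha_j^\pm=(a_j\pm\nu_j)/2$. Then, with the same range of $\kappa$,
\begin{multline*}
\Big\langle e^{M(g)}\prod_{j=1}^Je^{-a_jNV(E_j)/2}\,|P_N(E_j)|^{a_j}\,e^{i\pi\nu_j\#\{i:\,x_i>E_j\}}\Big\rangle\\
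=\sum_\kappa\cG_N^{[\kappa]}\Big(\prod_{j=1}^JC_\beta(\alpha_j^++\kappa_j,\alpha_j^--\kappa_j)+o(1)\Big).
\end{multline*}
\end{coro}

In particular, for $\Re a>-1$,
\[
\langle|P_N(E)|^a\rangle\sim C_\beta(\tfrac a2,\tfrac a2)\,e^{aNV(E)/2}\,(\pi N\rho(E))^{a^2/(2\beta)}\,(2\pi\rho(E)/r_*)^{ac_\beta}.
\]
In the Hermite case this is the convergence expected in \cite{LP}.

Exponents equal to $\beta$ give the $k$-point correlation functions $R_{k,N}$ of \eqref{density}, with no restriction to even $\beta$. For $s\in\R^k$, let $\cC_s$ consist of the $2k$ triples $(s_l,\pm1,\beta/2)$.

\begin{coro}[Correlation functions]\label{corR}
For every $\beta>0$ and $E\in(-1,1)$, locally uniformly in $s\in\R^k$,
\begin{align*}
\ell(E)^kR_{k,N}(E+\ell(E)s)&\to b_k\prod_{l<l'}|s_l-s_{l'}|^\beta\,\Lambda(\cC_s),\\
\ell_0^kR_{k,N}(1+\ell_0s)&\to b_k'\prod_{l<l'}|s_l-s_{l'}|^\beta\,\Ls(\cC_s).
\end{align*}
The constants $b_k,b_k'>0$ depend only on $k$ and $\beta$. The limits are the correlation functions of $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$.
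\end{coro}

We obtain no rate of convergence, and no closed form for $\Ls$ at non-integer exponents. Several cuts and mesoscopic separations are not treated. In the presence of a hard edge we prove only Theorem \ref{thhard}.

\subsection{Outline of the article and methods}
Section \ref{secest} collects probabilistic estimates. Their methods are known. The loop equation and the change of variables come from \cite{Jo,Sh,BFG,BLS}, and the a priori bound is of the type proved in \cite{MM}. The moment proof of the local law is due to Bourgade, Mody and Pain \cite{BMP}. We include proofs because we need particular forms of these results.

Section \ref{secmeth} contains the two main arguments. First we move all $N$ contours by one complex map, which removes the cancellations in \eqref{phigen}. This evaluates the average when each cluster is displaced from the real axis by a definite multiple of $(\log N)/N$, the multiple depending on $\kappa$. To return to the real axis, we show that shifting a cluster by one mean spacing can be compensated by carrying one particle across it. Up to any power of $N$, the normalized average therefore contains only frequencies close to the integers. This is a rigorous form of a principle from Haldane's theory of one-dimensional fluids \cite{Ha}.

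The results stated above are deduced in Section \ref{seclim}.

\section{Loop equations and local estimates}\label{secest}

Constants $C,c>0$ do not depend on $N$, which is assumed large, and $\|\cdot\|_q$ is the $L^q$ norm for \eqref{density}. We write $\mu(f)=\int f\,d\mu$ and $f[x,y]=(f(x)-f(y))/(x-y)$. Let $I_t=[-1-t\delta_0,1+t\delta_0]$ with $\delta_0$ small. Fix a smooth cutoff $\chi$ that equals $1$ on $I_3$ and is supported in $I_4$. Put
\[
\Nout=\#\{i:x_i\notin I_1\},\qquad \cO=\sum_{x_i\notin I_1}\log(2+|x_i|).
\]

\subsection{Changes of variables}
Let $W(z)=\int(z-x)^{-1}d\mu(x)$ and $\sigma(z)=\sqrt{z^2-1}\sim z$, so that $V'/2-W=r\sigma$ near $[-1,1]$. Define
\[
\Xi\psi=\tfrac12V'\psi-\int\psi[\cdot,y]\,d\mu(y),\qquad
\cR f=\frac{\chi}{\pi r}\int_{-1}^1\frac{f[\cdot,y]\,dy}{\sqrt{1-y^2}} .
\]
Equivalently,
\begin{equation}\label{pv}
\Xi\psi(x)=\tfrac12\Veff'(x)\psi(x)+\mathrm{p.v.}\!\int\frac{\psi(y)\,d\mu(y)}{x-y}.
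\end{equation}
For the Chebyshev polynomials one has $\cR\mathsf T_n=\chi\mathsf U_{n-1}/r$. With the notation \eqref{cheb}, this gives, for polynomials and then for all smooth functions,
\begin{equation}\label{inverse}
\Xi\cR f=f-f_0\ \text{ on }I_3,\qquad \mu(f'\,\cR h)=(f,h),\qquad c_\beta\,\mu((\cR f)')=\mathfrak m(f).
\end{equation}
Integrating the formula for $\cR(w-\cdot)^{-1}$ in $w$ gives
\begin{equation}\label{Rlog}
\cR\log(z-\cdot)\,(x)=-\frac{\chi(x)}{r(x)}\int_z^\infty\frac{dw}{\sigma(w)(w-x)} .
\end{equation}
Since $\Veff'=0$ on $(-1,1)$, symmetrization gives $\mu^{\otimes2}(\psi\dd)=\mu(V'\psi)$ and
\begin{equation}\label{Qform}
Q(\psi,\phi):=\tfrac12\mu^{\otimes2}(\psi\dd\,\phi\dd)+\tfrac12\mu(V''\psi\phi)=\mu(\phi\,(\Xi\psi)').
\end{equation}

Let $\psi$ be smooth and supported in $I_4$. Put $T=\mathrm{id}+\psi/N$ and $K=\log(1+\psi\dd/N)$. The substitution $x_i\mapsto Tx_i$ multiplies \eqref{density}, Jacobian included, by $e^{\cH_\psi}$, where
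\begin{align}
\cH_\psi&=\frac\beta2\sum_{i,j}K(x_i,x_j)+\beta c_\beta\sum_i\log T'(x_i)-\frac{\beta N}2\sum_i(V\circ T-V)(x_i)\notag\\
&=\tfrac\beta2M^{\otimes2}(K)+M(\mathsf e_\psi-\beta\Xi\psi)+\cH^0_\psi .\label{H}
\end{align}
Here
\begin{align*}
\mathsf e_\psi&=\beta c_\beta\log T'+\beta\int\big(NK(\cdot,y)-\psi[\cdot,y]\big)d\mu(y)-\tfrac\beta2\big(N(V\circ T-V)-V'\psi\big),\\
\cH^0_\psi&=\beta c_\beta N\mu(\log T')+\tfrac\beta2N^2\big(\mu^{\otimes2}(K)-\mu(V\circ T-V)\big).
\end{align*}
The infinitesimal version is the loop equation: for a smooth observable $\Phi$,
\begin{equation}\label{loop}
\beta\Big\langle\Phi\Big(NM(\Xi\psi)-\tfrac12M^{\otimes2}(\psi\dd)-c_\beta\sum_i\psi'(x_i)\Big)\Big\rangle=\Big\langle\sum_i\psi(x_i)\partial_i\Phi\Big\rangle .
\end{equation}

\subsection{Fluctuation bounds}

\begin{lemma}\label{lemmacro}
For each $t$ we have $\langle e^{t\cO}\rangle\to1$. There is an integer $p$ such that $\|\Nout\|_q\le C\sqrt q$ and $\|M(f)\|_q\le C\sqrt q\,\|f\|_{C^p}$ for all $q\ge1$ and all $f$.
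\end{lemma}

\begin{proof}
With $\epsilon=N^{-2}$, let
\[
\mathcal D^2=-\iint\log|x-y+i\epsilon|\,dM\,dM=\int_0^\infty|\widehat M(t)|^2e^{-\epsilon t}\,\frac{dt}t .
\]
Bounding $|x_i-x_j|$ by $|x_i-x_j+i\epsilon|$ gives
\[
\sum_{i\ne j}\log|x_i-x_j|-N\sum_iV(x_i)\le-\mathcal D^2-N\sum_i\Veff(x_i)-N^2\mu(U)+CN\log N.
\]
Jensen's inequality with respect to $\mu^{\otimes N}$ gives $\log Z_N\ge-\frac\beta2N^2\mu(U)-CN$. Since $\Veff\ge c\log(2+|x|)$ off $I_1$,
\begin{equation}\label{apriori}
\langle e^{c\mathcal D^2+cN\cO}\rangle\le e^{CN\log N}.
\end{equation}
Splitting the Fourier integral of $\chi f$ at frequency $N$ shows that
\[
|M(f)|\le C\|f\|_{C^2}(1+\mathcal D+\Nout).
\]

Outside an event of probability $e^{-cN^{4/3}}$ we have $\mathcal D+\cO\le N^{2/3}$. The function $\sum_{i\ge2}\log|x-x_i|-NU(x)$ is then at most $o(N)\log(2+|x|)$, and its $\mu$-mean is $o(N)$. Given $x_2,\dots,x_N$ with these two properties, the conditional probability of $x_1\notin I_1$ is at most $e^{-cN}$, the denominator being bounded by Jensen's inequality. Hence $\Nout>0$ has probability at most $e^{-cN}$. Together with \eqref{apriori} and H\"older's inequality, this proves the first claim, and also
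\[
\|\Nout\|_q\le Ce^{-cN/q}\min(N,\log N+q/N)\le C\sqrt q .
\]

Call $(A_q)$ admissible if, for some $p$, $\|M(f)\|_q\le A_q\|f\|_{C^p}$ for all $f$ and all even $q$. We have shown that $C\min(N,\sqrt{N\log N+q})$ is admissible. Suppose that $(A_q)$ is admissible. Let $f$ be real, of norm one in a sufficiently high $C^p$, and let $\psi=\cR f$. Inserting the Fourier integral of $\psi$ in $\psi[x,y]=\int_0^1\psi'(tx+(1-t)y)\,dt$ gives $\|M^{\otimes2}(\psi\dd)\|_q\le CA_{2q}^2$. Then \eqref{loop} with $\Phi=M(\Xi\psi)^{q-1}$ gives
\[
\|M(\Xi\psi)\|_q\le C(\sqrt q+A_{2q}^2/N).
\]
By \eqref{inverse}, $|M(f-\Xi\psi)|\le C\Nout$. So $C\min(N,\sqrt q+A_{2q}^2/N)$ is admissible. One iteration gives $C\min(N,\log N+\sqrt q)$, and a second gives $C\sqrt q$.
\end{proof}

\begin{lemma}[Local law]\label{lemlocal}
Let $m(z)=M((z-\cdot)^{-1})$, where $\Re z\in I_2$ and $0<\eta=\Im z\le\delta_0$. Then
\[
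\|m(z)\|_q\le\frac{C\sqrt q}\eta+\frac C{N\eta^2|\Im W(z)|}.
\]
\end{lemma}

\begin{proof}
Take $\psi=\chi/(z-\cdot)=(z-\cdot)^{-1}-h$. The function $h$ vanishes on $I_3$ and has bounded derivatives. Therefore
\[
M^{\otimes2}(\psi\dd)=m^2+O(N\Nout),\qquad \Xi\psi=\frac{V'(z)/2-W(z)}{z-\cdot}+g_z,
\]
where $g_z$ is bounded in every $C^p$, uniformly in $z$. Put $\Sigma=\sum_i|z-x_i|^{-2}$ and
\[
D=N(V'(z)-2W(z))-m=N(V'(z)-W(z))-\sum_i(z-x_i)^{-1}.
\]
The inner bracket in \eqref{loop} equals $\frac12mD+O(N|M(g_z)|+N\Nout+\Sigma)$.

The quantity $|\Im W|/\eta=\int|z-x|^{-2}d\mu$ tends to infinity as $z$ approaches $[-1,1]$. So for small $\delta_0$,
\[
|D|\ge\Im D\ge\tfrac N2|\Im W|+\eta\Sigma\ge N\eta+\eta\Sigma .
\]
Apply \eqref{loop} with $\Phi=m^{q-1}\overline m^{\,q}/D$ and use $|\psi|\le1/\eta$. We get
\[
\langle|m|^{2q}\rangle\le C\Big\langle|m|^{2q-1}\Big(\frac{1+|M(g_z)|+\Nout}\eta+\frac1{N\eta^2|\Im W|}\Big)\Big\rangle+\frac{Cq}{\eta^2}\langle|m|^{2q-2}\rangle .
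\]
H\"older's inequality and Lemma \ref{lemmacro} finish the proof.
\end{proof}

Now fix \emph{centres} $e_0=1$ and $e_1,\dots,e_J\in(-1,1)$. The latter may depend on $N$, but they stay away from each other and from $\pm1$. From now on $\ell_j=\ell(e_j)$ for $j\ge1$. The \emph{windows of size $S$} are the intervals $|x-e_j|\le S\ell_j$. For a large constant $L$, put
\begin{gather*}
d_j(x)=|x-e_j|+L\ell_j,\\
d=\min(1,d_0,\dots,d_J),\qquad \nn=N\min(1,d_0^{3/2},d_1,\dots,d_J).
\end{gather*}
Thus $\nn(x)\ge cL$ is the typical number of particles at the scale $d(x)$. Dyadic summation gives, for $\gamma>0$,
\begin{equation}\label{dyadic}
N\int_{\nn\ge R}\nn^{-1-\gamma}d\mu\le CR^{-\gamma},\qquad N\int_{\nn\le R}\nn^{-1+\gamma}d\mu\le CR^{\gamma}.
\end{equation}
We write $f\prec h$ if $|f^{(p)}|\le C_p\,h\,d^{-p}$ for all $p\ge0$, and similarly for functions of two variables. Let
\begin{align*}
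X_R&=\sup\big\{|M(f)|:\ |f^{(p)}|\le\nn^{-1/3}d^{-p}\text{ for }p\le4,\ f=0\text{ on }\{\nn<R\}\big\},\\
X_*&=\sup\{|M(f)|:\|f\|_{C^4}\le1\},
\end{align*}
and $X=X_0$. Using the definition twice gives
\begin{equation}\label{quad}
K\prec\nn(x)^{-1/3}\nn(y)^{-1/3}\quad\Longrightarrow\quad|M^{\otimes2}(K)|\le CX^2 .
\end{equation}

\begin{lemma}\label{lemX}
We have $\|X_*\|_q\le C\sqrt q$ and $\|X_R\|_q\le C\sqrt q\,\max(L,R)^{-1/3}$, with $C$ independent of $L$ and $R$.
\end{lemma}

\begin{proof}
The part of $f$ outside $I_1$ is controlled by $\Nout$. Decompose the rest by a smooth partition of unity into intervals in $I_2$ of length comparable to $d$. There are boundedly many intervals for each dyadic value of $\nn$. For $z$ above such an interval with $\eta\le\delta_0d$, we have $N|\Im W(z)|\ge c\eta\nn/d^2$. Hence $\|m(z)\|_q\le C\sqrt q\,d^2/\eta^3$.

The corresponding piece of $f$ has an almost analytic extension with $|\bar\partial f|\le C\nn^{-1/3}\eta^3d^{-4}$, supported in a box of area $Cd^2$. By the Cauchy--Pompeiu formula it contributes at most $C\nn^{-1/3}d^{-4}\iint\eta^3|m|$. This bound does not depend on $f$, and its norm is at most $C\sqrt q\,\nn^{-1/3}$. Now sum over the intervals. For $X_*$, use intervals of fixed length.
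\end{proof}

\begin{lemma}[Singular weights]\label{lemsing}
The number $\cN$ of particles in windows of any fixed size satisfies $\|\cN\|_q\le C\sqrt q$. If $w_j\ge1$, $w_j=1$ off $[-S,S]$ and $\int_{-S}^Sw_j\le A$, then
\[
\Big\langle\prod_{j}\prod_iw_j\big((x_i-e_j)/\ell_j\big)\Big\rangle\le C(S,A).
\]
\end{lemma}

\begin{proof}
We may assume $S\geq1$. Let $Y=\sum_j(1+\ell_j|m(e_j+i\ell_j)|)$. By Lemma \ref{lemlocal}, $\|Y\|_q\le C\sqrt q$. At $z=e_j+i\ell_j$,
\begin{equation}\label{field}
\ell_j\Big|\sum_i\frac1{z-x_i}-\frac N2V'(z)\Big|=\ell_j|m-Nr\sigma|\le CY.
\end{equation}
The imaginary part gives $\sum_i(1+(x_i-e_j)^2/\ell_j^2)^{-1}\le CY$, so $\cN\le CY$. Below, $\cN$ refers to windows of size $2S$.

Condition on the labels of the particles in each window of size $S$, and on the positions of all other particles. As a function of one rescaled variable $s\in[-S,S]$, the conditional density has the form $|\mathsf p(s)|^\beta e^{u(s)}$. Here the polynomial $\mathsf p$ accounts for the particles in the same window of size $2S$. By \eqref{field} and its imaginary part, $\cN+\sup|u'|\le CY$. The left side changes by at most $C\cN$ when the unconditioned particles move. So we may replace $Y$ by its infimum $Y_*$ over their positions.

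Apply Markov's inequality for polynomials on an interval of length $c/Y_*$ that contains the maximum point. It shows that the supremum of the density in one variable is at most $CY_*^3$ times its integral in that variable. By iteration, the joint conditional density is at most $(CY_*^3)^{\cN}$. The conditional expectation is therefore at most $(CAY^3)^{CY}$, which has bounded mean.
\end{proof}

\subsection{Local point processes}
We use the following facts. For the Hermite ensemble, $\Pi_j=\sum_i\delta_{(x_i-e_j)/\ell_j}$ converges in law to $\mathrm{Airy}_\beta$ if $j=0$ \cite{RRV}. If $j\ge1$, it converges to the stationary process $\mathrm{Sine}_\beta$, scaled to intensity one, even when $e_j$ varies with $N$ \cite{VV}. Up to scale, the counting function of $\mathrm{Sine}_\beta$ is $x\mapsto\mathsf a_x(\infty)/2\pi$, where \cite{VV}
\begin{equation}\label{sse}
d\mathsf a_x=x\tfrac\beta4e^{-\beta t/4}dt+\Re\big((e^{-i\mathsf a_x}-1)\,dB\big),\qquad\mathsf a_x(0)=0,
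\end{equation}
and $B$ is a complex Brownian motion.

\begin{lemma}\label{lempp}
Let $V$ be regular one-cut and let the centres converge. Then $\Pi_0,\dots,\Pi_J$ converge jointly to independent $\mathrm{Airy}_\beta$ and $\mathrm{Sine}_\beta$ processes.
\end{lemma}

\begin{proof}
Step 1: marginals. We follow Shcherbina \cite{Sh}. In the Hermite ensemble, let $f\in C_c^\infty$ be real and $\psi=\cR f/\beta$. By \eqref{H}, the quantity $\sum_if(Tx_i)-N\mu(f)+\cH_\psi$ is a convergent constant plus $O(\Nout+(1+X_*^2)/N)$. Asymptotically, $T$ acts on $\Pi_j$ as a translation, which is trivial if $j=0$. By stationarity,
\[
\langle\Phi(\Pi_j)e^{M(f)}\rangle-\langle\Phi(\Pi_j)\rangle\langle e^{M(f)}\rangle\to0
\]
for bounded continuous $\Phi$. So $\Pi_j$ is asymptotically independent of any finite family of smooth linear statistics.

Let $\mathsf t$ be the increasing map that carries the semicircle law to $\mu$. It is analytic near $[-1,1]$, with $\mathsf t'>0$, because both densities vanish like square roots. Condition all particles to lie in a small neighbourhood of $[-1,1]$. By the two equilibrium conditions, continued analytically, the pullback of \eqref{density} has a density proportional to $e^{\mathcal Q}$ with respect to the Hermite law, where
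\[
\mathcal Q=\tfrac\beta2M^{\otimes2}(\log\mathsf t\dd)+\beta c_\beta M(\log\mathsf t').
\]
By Lemma \ref{lemX}, $\mathcal Q$ is tight under both laws. Hence the normalizing constants are bounded above and below, and $e^{\mathcal Q}$ is uniformly integrable. Approximating $\log\mathsf t\dd$ by polynomials in $C^8$ approximates $\mathcal Q$, in probability, by functions of finitely many linear statistics. So $\Pi_j$ has the same limit under both laws.

Step 2: separate translations. We use the entropy form of the Mermin--Wagner argument; compare \cite{FP}. Let $j\ge1$, and let $\psi$ be real and supported near $\lim e_j$, with $\psi\rho=t$ at that point. Points have zero $H^{1/2}$ capacity, so $Q(\psi,\psi)$ can be made arbitrarily small. The numbers $-\langle\cH_{\pm\psi}\rangle$ are relative entropies, hence nonnegative. Their sum tends to $\beta Q(\psi,\psi)$, because the first-order terms cancel. By Pinsker's inequality, every joint limit law is invariant under translation of the $j$th component alone by $t$.

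Step 3: ergodicity. By the mean ergodic theorem, it remains to show that $\mathrm{Sine}_\beta$ is ergodic. (See \cite{DM} for quantitative decorrelation.) The family $\mathsf a_{h+x}-\mathsf a_h$ solves \eqref{sse} with $B$ replaced by $B^h=\int e^{-i\mathsf a_h}dB$. It\^o's formula for $e^{\beta t/4-i\mathsf a_h}$ shows that $\int_0^te^{-i\mathsf a_h}$ is $O(1/h)$ in $L^2$. So the brackets between $B$ and $B^h$ vanish as $h\to\infty$, and the pair tends to two independent Brownian motions. The process and its translate are the same measurable function of $B$ and of $B^h$, whose laws do not depend on $h$. Approximation by continuous functions now shows that $\mathrm{Sine}_\beta$ is mixing.
\end{proof}

By Lemma \ref{lemsing}, the limit processes have locally bounded intensity. In particular they almost surely avoid any given point.

\section{Asymptotic methods for singular averages}\label{secmeth}

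\subsection{Clusters at complex positions}
The function $v(z)=-N\int_z^1\rho$ is analytic and invertible near compact subsets of $(-1,1)$. In the coordinate $v$ the mean spacing is one. In this section the bulk clusters are placed at
\[
z_k=v^{-1}(u_j+s_k),\qquad u_j=v(E_j)+o(N),\qquad\Im u_j=O(\log N).
\]
For real $u$, let $\varphi_N(u)$ be the average \eqref{phigen}. The $s_k$ may depend on $N$, provided that they converge and that the profiles stay bounded in $L^q_{\mathrm{loc}}$ for some $q>1$. Limits then refer to the limiting clusters. In formulas with an index $k$, the letter $j$ denotes the cluster of $k$.

To define $\varphi_N(u)$ for complex $u$, choose real centres with $t_j=u_j-v(e_j)=O(\log N)$. Put
\[
h_j(x)=N\big(v^{-1}(v(x)+t_j)-x\big),\qquad y_k=v^{-1}(v(e_j)+s_k).
\]
At the edge put $h_0=0$ and $y_k=z_k$. In all cases $z_k=y_k+h_j(y_k)/N$, and $h_j$ and its derivatives are $O(\log N)$.

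Let $\psi$ be complex, smooth and supported in $I_4$, with $\psi=o(N)$ and $|\psi'|\le N/10$. Suppose that $\psi=h_j$ on the $j$th window of size $S=2+2\max|s_k|$. Define
\begin{gather*}
F=g+\sum_k\alpha_k\log(y_k+i0\varepsilon_k-\cdot),\qquad G=g\circ T-g+\sum_k\alpha_kK_k,\\
K_k(x)=\log\frac{z_k-Tx}{y_k-x}=\log\Big(1+\frac{h_j(y_k)-\psi(x)}{N(y_k-x)}\Big).
\end{gather*}
Let $\mathfrak g(y_k)=\int\log(y_k+i0\varepsilon_k-x)\,d\mu(x)$. We set
\begin{equation}\label{defphi}
\varphi_N(u)=\Big\langle\exp\Big(M(F)+\sum_iG(x_i)+\cH_\psi+N\sum_k\alpha_k\big(\mathfrak g(y_k)-\tfrac12V(z_k)\big)\Big)\Big\rangle .
\end{equation}
This is the integral \eqref{phigen} with every variable running over the curve $T(\R)$.

The value does not depend on the choices. Any two such curves are graphs over $\R$ that contain the arcs $v^{-1}(u_j+[-S/2,S/2])$ and are real near the edge cluster. Interpolate linearly between the graphs by maps $T_t$, and let $\mathcal I_t$ be the pulled-back integrand on the chamber $x_1<\dots<x_N$. The integrand is holomorphic wherever the curve moves, so
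\[
\partial_t\mathcal I_t=\sum_i\partial_{x_i}\big(\mathcal I_t\,\partial_tT_t(x_i)/T_t'(x_i)\big).
\]
This is integrable, and its integral is zero because $\mathcal I_t$ vanishes on the walls.

In particular, \eqref{defphi} agrees with \eqref{phigen} for real $u$. Now take for $\psi$ the sum of the $h_j$ multiplied by fixed cutoffs. With the centres held fixed, this shows that $\varphi_N$ is holomorphic in $u$. Since $\|\psi\|_{C^1}=O(\log N)$, Lemmas \ref{lemmacro} and \ref{lemsing} also give the crude bound
\begin{equation}\label{crude}
|f_N(u)|\le e^{CN\log N},\qquad\text{where}\quad f_N(u):=e^{i\pi\sum_{j\ge1}\nu_ju_j}\varphi_N(u).
\end{equation}

\subsection{Contour deformation: a single representation}
Let $\cA_N$ be the amplitude \eqref{defA}.

\begin{proposition}\label{propline}
There are functions $\Lambda$ and $\Ls$, depending only on $\beta$, with the following property. If $\Im u_j=\frac{\Re\nu_j}{\pi\beta}\log N+O(1)$ for all $j\ge1$, then
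\[
f_N(u)/\cA_N\longrightarrow\Ls(\cC_0)\prod_{j\ge1}\Lambda(\cC_j).
\]
Both functions are positive on clusters that have real exponents and are invariant under $(s,\varepsilon)\mapsto(\bar s,-\varepsilon)$.
\end{proposition}

\begin{proof}
Step 1: the contour. Choose the centres so that $t_j=\frac{i\nu_j}{\pi\beta}\log N+O(1)$. Let
\[
\tilde y_k=e_j+i\varepsilon_k\ell_j,\qquad\tilde F=g+\sum_k\alpha_k\log(\tilde y_k-\cdot),\qquad\tilde\psi=\cR\tilde F/\beta .
\]
We evaluate \eqref{Rlog} along vertical rays. Since $r\sigma(e_j\pm i0)=\pm i\pi\rho(e_j)$, we get $\rho(e_j)\tilde\psi(e_j)=\frac{i\nu_j}{\pi\beta}\log N+O(1)$. Hence
\[
\tau_j=\rho(e_j)\big(h_j(e_j)-\tilde\psi(e_j)\big),\qquad j\ge1,
\]
is bounded. Passing to a subsequence, we assume that it converges, and we also write $\tau_j$ for the limit.

Let $\chi_{j,L}(x)=\chi_\circ((x-e_j)/(L\ell_j))$, where $\chi_\circ$ is a fixed cutoff that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. In \eqref{defphi} we take
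\[
\psi=\tilde\psi+\phi,\qquad\phi=\sum_{j\ge0}\chi_{j,L}\,(h_j-\tilde\psi).
\]
On the rays, $|\sigma(e_j\pm it)|\ge c(1+t)$ in the bulk, and $|\sigma(1\pm it)|\ge c\max(\sqrt t,t)$. So \eqref{Rlog} gives
\begin{equation}\label{psibound}
\psi'\prec N/\nn,\qquad|\psi|\le C\big(\log N+(N/\nn)^{1/3}\big),\qquad\psi\prec d^{-1/2}\ \text{ near }1.
\end{equation}
The constants are $O(\log L)$, because $|h_j-\tilde\psi|\le C\log L$ on the bulk windows of size $2L$.

Let $\nmin$ and $\nmax$ be the smaller and the larger of $\nn(x)$ and $\nn(y)$. We claim that, for large $L$ and again with constants $O(\log L)$,
\begin{equation}\label{kernel}
\psi[x,y]/N\prec\nmin^{-1/6}\,\nmax^{-2/3},\qquad K\prec\nmin^{-1/6}\,\nmax^{-2/3}.
\end{equation}
The second bound follows from the first. If $|x-y|\le\frac12\max(d(x),d(y))$, write $\psi[x,y]$ as an average of $\psi'$. Otherwise, by Leibniz's rule, it suffices to show that
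\[
|\psi(x)-\psi(y)|+\frac{Nd(x)}{\nn(x)}+\frac{Nd(y)}{\nn(y)}\le CN|x-y|\,\nmin^{-1/6}\,\nmax^{-2/3}.
\]
If $x$ and $y$ are near the same bulk centre, the left side is at most $C\log(2+\nmax)$, and $N|x-y|\ge c\nmax$. If both are near the edge, it is at most $C(N/\nmin)^{1/3}$, and $|x-y|\ge c(\nmax/N)^{2/3}$. In the remaining case $|x-y|\ge c$, and the second bound of \eqref{psibound} suffices. This proves \eqref{kernel}.

Call a sequence of functions \emph{local} if, for each $j$, it converges locally uniformly in the variable $s=(x-e_j)/\ell_j$ to a limit determined by the \emph{data at $j$}. These data are $\beta$, $L$, $\cC_j$, $\tau_j$, and whether or not $j=0$. In the variable $s$, the measure $N\mu$ tends to $ds$ in the bulk and to $\pi^{-1}\sqrt{\max(-s,0)}\,ds$ at the edge. By \eqref{Rlog}, with all derivatives,
\begin{align*}
\frac{\tilde\psi'}N&\to\sum_\pm\frac{\pm i\alpha_j^\pm}{\pi\beta(\pm i-s)}&&(j\ge1),\\
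\frac{\tilde\psi}{N\ell_0}&\to-\sum_\pm\frac{\alpha_0^\pm}\beta\int_{\pm i}^{\pm i\infty}\frac{dw}{\sqrt w\,(w-s)}&&(j=0).
\end{align*}
So $\psi'/N$, $\phi/(N\ell_j)$ and $K_k$ are local. The kernel $K$ is local when both variables are near one centre. It tends to zero when they are near different centres.

Step 2: the random part. By \eqref{H}, the exponent in \eqref{defphi} is $M(f)+\frac\beta2M^{\otimes2}(K)+\mathcal L$, where
\begin{align*}
f&=F-\tilde F_0-\beta\Xi\psi+G+\mathsf e_\psi,\\
\mathcal L&=\cH_\psi^0+N\mu(G)+N\sum_k\alpha_k\big(\mathfrak g(y_k)-\tfrac12V(z_k)\big).
\end{align*}
Here $\tilde F_0$ is the zeroth Chebyshev coefficient of $\tilde F$, which is bounded. Off $I_1$ we have $\Re f\le C\log(2+|x|)$. On $I_3$, by \eqref{inverse},
\[
f=(F-\tilde F)-\beta\Xi\phi+G+\mathsf e_\psi .
\]
Outside the windows of size $3L$, the first two terms are $\prec\sum_j\ell_j/d_j\le C\nn^{-2/3}$. There also $G\prec\nn^{-2/3}$, by \eqref{kernel} with $y=e_j$. In $\mathsf e_\psi$, the first term is $\prec1/\nn$. The second is $\prec N\int\nmax^{-4/3}d\mu(y)\le C\nn^{-1/3}$, by \eqref{dyadic}. The third is $\prec N^{-1/3}$, since $\psi\prec N^{1/3}$. So $f\prec\nn^{-1/3}$ on $I_3$ outside these windows.

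The terms $G$ and $\mathsf e_\psi$ are local, the latter by dominated convergence. So is $\Xi\phi$, by \eqref{pv}: the rescaled $\phi\rho$ converges in a H\"older norm, and $N\ell_0\Veff'/2\to\sqrt{\max(s,0)}$ at the edge. The term $F-\tilde F$ is local away from the real points $s_k$, where it has logarithmic singularities. On the windows, $|e^f|\le C\omega_j$ up to a bi-Lipschitz change of the variable.

Split $f$ with the cutoffs $\chi_{j,3L}$. The exponential of the inner part of $M(f)$ is bounded in $L^q$, by Lemma \ref{lemsing}. The outer part has real part at most $C_L(X+\cO)$, so its exponential is bounded in every $L^p$. By \eqref{quad} and \eqref{kernel}, $|M^{\otimes2}(K)|\le C(\log L)X^2$. By Lemma \ref{lemX}, the exponential of this quantity is bounded in any prescribed $L^p$ once $L$ is large. Hence, for $L$ large and fixed,
\[
\mathcal Y=\exp\big(M(f)+\tfrac\beta2M^{\otimes2}(K)\big)
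\]
is bounded in $L^{q'}$ for some $q'>1$.

Now truncate $f$ and $K$ with $\sum_j\chi_{j,R}$. When $\Nout=0$, the exponent changes by at most $C_LX_{cR}(1+X)$. This tends to zero in probability as $R\to\infty$, uniformly in $N$. By Lemma \ref{lempp}, the truncated exponent converges in law to a sum of independent variables, the $j$th of which is determined by the data at $j$. The same tail estimate shows that each of them converges in probability as $R\to\infty$. By uniform integrability, $\langle\mathcal Y\rangle$ tends to a product over $j$ of numbers determined by the data at $j$.

Step 3: the deterministic part. Write $A\simeq B$ if $A-B$ converges to a sum over $j$ of numbers determined by the data at $j$. By \eqref{dyadic}, $N\mu(h)\simeq0$ whenever $h$ is local and $|h|\le C\nn^{-4/3}$. Likewise the cubic Taylor remainder of $K$, which is $O(\nmin^{-1/2}\nmax^{-2})$, has $N^2\mu^{\otimes2}$-integral $\simeq0$. Since $\phi$ is supported in the windows, we also have $Q(\phi,\phi)\simeq0$ and $\mu(\phi')\simeq0$. The cubic Taylor remainder of $V\circ T$ and the quadratic one of $g\circ T$ contribute $o(1)$, because $\mu(|\psi|^3)=o(N)$.

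The terms of order $N$ in $\cH^0_\psi$ cancel. By \eqref{inverse} and \eqref{Qform},
\begin{equation}\label{det1}
\cH^0_\psi\simeq\beta c_\beta\mu(\psi')-\tfrac\beta2Q(\psi,\psi)\simeq\mathfrak m(\tilde F)-\tfrac1{2\beta}(\tilde F,\tilde F)-\mu(\phi\tilde F').
\end{equation}
In $N\mu(K_k)$ we may linearize the logarithm, and then replace $y_k$ by $\tilde y_k$ in the denominator. Both errors are local and $O(\nn^{-4/3})$. Thus
\[
N\mu(K_k)\simeq h_j(y_k)W(\tilde y_k)-\int\frac{\psi(x)\,d\mu(x)}{\tilde y_k-x},
\]
and
\begin{equation}\label{det2}
N\mu(G)\simeq\sum_k\alpha_kh_j(y_k)W(\tilde y_k)+\tfrac1\beta(\tilde F,\tilde F)+\mu(\phi\tilde F').
\end{equation}
In the bulk, $N\mathfrak g$ continues from the side $\varepsilon_k$ as $NV/2-i\pi\varepsilon_kv$, and $\mathfrak g'=W$. Hence
\begin{equation}\label{det3}
N\mathfrak g(y_k)+h_j(y_k)W(\tilde y_k)-\tfrac N2V(z_k)=-i\pi\varepsilon_k(u_j+s_k)+o(1).
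\end{equation}
At the edge, the left side equals $-N\int_1^{z_k}r\sigma$, which tends to $-\frac23s_k^{3/2}$. Adding \eqref{det1}--\eqref{det3}, we get
\[
\mathcal L+i\pi\sum_{j\ge1}\nu_ju_j\simeq\mathfrak m(\tilde F)+\tfrac1{2\beta}(\tilde F,\tilde F).
\]

With $\zeta=z-\sigma(z)$, the function $\log(z-\cdot)$ has Chebyshev coefficients $-2\zeta^n/n$ for $n\ge1$. So the right side is the logarithm of \eqref{defA}, with $\zeta(\tilde y_k)$ in place of $\zeta_k$ and $1-\zeta(\tilde y_k)\zeta(\tilde y_l)$ in place of $D_{kl}$. The ratio of the last two quantities tends to $4\pi$ for opposite sides of one bulk cluster, to $\sqrt{i\varepsilon_k}+\sqrt{i\varepsilon_l}$ within the edge cluster, and to $1$ otherwise. The right side is therefore $\simeq\log\cA_N$.

Step 4: removal of $L$ and $\tau$. We have shown that $f_N/\cA_N$ tends to a product whose $j$th factor is determined by the data at $j$. An empty edge cluster contributes $1$. So each factor is itself the limit of $f_N/\cA_N$ in a problem with one cluster, and it does not depend on $L$.

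Let $\Lambda(\tau)$ be this limit for one bulk cluster. With the centre fixed, $u$ is a holomorphic function of $\tau$, and the convergence holds along every convergent sequence of values of $\tau$. Hence it is locally uniform, and $\Lambda(\tau)$ is entire. Next keep $u$ fixed and move the centre by $-t\ell_1$, with $t$ real. By \eqref{Rlog}, the value $\tilde\psi(e_1)$ changes by $o(1)$. So $\tau$ changes by $t+o(1)$, while $f_N(u)$ is unchanged. Thus $\Lambda(\tau+t)=\Lambda(\tau)$, and $\Lambda$ does not depend on $\tau$. The limit is therefore the same along all subsequences.

For a symmetric cluster with real exponents, take $g=0$ and $u$ real. Then $\psi$, $f$ and $\mathcal L$ are real, and the limit is the mean of a positive random variable.
\end{proof}

\subsection{Transfer of particles}

\begin{proposition}\label{propgap}
Let $\Delta_j$ be the forward difference with step one in $u_j$. There is a constant $C_0$ such that, for every $m\ge0$ and real $u$,
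\[
|\Delta_j^mf_N(u)|\le C_mN^{C_0-m/60}.
\]
\end{proposition}

\begin{proof}
We display only the variable $u=u_j$. Let $F_u$ be the function $F$ with $y_k=z_k$, and let $\Phi_u=e^{M(F_u)}$. Up to a bounded factor that does not depend on $u$, we have $f_N(u)=\langle\Phi_u\rangle$.

Fix $1<q'<q$. The variable $|\Phi_u|^{q'}$ has the same form as $\Phi_u$, with the triples $(s_k,\varepsilon_k,q'\alpha_k/2)$ and $(\bar s_k,-\varepsilon_k,q'\bar\alpha_k/2)$. These clusters have $\Re\nu=0$. So Proposition \ref{propline} gives
\begin{equation}\label{poly}
\|\Phi_u\|_{q'}\le N^{C_0}.
\end{equation}

We use $v$ as the coordinate of the particles, extended to a diffeomorphism of $\R$ from a fixed interval around $E_j$ that contains no other cluster. Let $\mathsf P$ be the density \eqref{density} in this coordinate. Let $\Omega$ be the event $\sup_t|M((-\infty,t])|\le N^{5/6}$. Smoothing the indicator at scale $cN^{-1/6}$ in $x$ and using $X_*$, we see that this supremum exceeds $\frac12N^{5/6}$ with probability at most $e^{-cN^{1/3}}$.

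Step 1: the moves. Put $R=\lfloor N^{1/30}\rfloor$ and $b=c_0N/R$, with $c_0$ small. For $1\le l\le R$ let
\[
t_l^\pm=v(E_j)\pm(R+l)b,\qquad\mathcal W_l=[t_l^-,t_l^-+b/2].
\]
Let $\vartheta$ be a smooth step that rises from $0$ to $1$ on $[-1,1]$. For $s\in\mathcal W_l$ put
\[
T_l(v)=v+\vartheta\Big(\frac{v-s}L\Big)-\vartheta\Big(\frac{v-t_l^+}L\Big).
\]
The \emph{move} $l$ has a parameter $(s,y)$, where $y$ is a particle of the configuration $x$. It replaces $x$ by
\[
\mathsf S_lx=T_l(x\setminus y)\cup\{s\}.
\]

For a configuration $\tilde x$ with $k$ particles in $[t_l^+-1,t_l^++2]$, let $\pi_l(\cdot\,|\tilde x)$ be the uniform probability density on those points of $[t_l^+,t_l^++1]$ that are at distance at least $1/(4k+4)$ from $\tilde x$. It is at most $2$. We give the parameter the measure
\[
\varpi_l=\frac{1_{\mathcal W_l}(s)\,ds}{\#(\mathsf S_lx\cap\mathcal W_l)}\ \sum_{y\in x}\pi_l(y\,|\,x\setminus y)\,\delta_y .
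\]
For every integrable symmetric function $\Psi$,
\begin{equation}\label{cover}
\int dx\int d\varpi_l\ \Psi(\mathsf S_lx)\prod_{v\in x\setminus y}T_l'(v)=\int\Psi(x')\,1_{\{x'\cap\mathcal W_l\ne\emptyset\}}\,dx' .
\end{equation}
To see this, integrate out $y$, change variables by $T_l$, and note that $s$ may be any of the particles of $x'$ in $\mathcal W_l$.

The move replaces $M$ by
\begin{equation}\label{defect}
(T_l)_*M+\varsigma,\qquad\varsigma=(T_l)_*(N\mu)-N\mu+\delta_s-\delta_{T_ly}.
\end{equation}
Since the shift is exactly one, $\varsigma$ is the sum of two bounded measures \emph{of total mass zero}. They are supported within $O(L)$ of $s$ and of $t_l^+$.

For a set $A$ of boundedly many indices, perform the moves in increasing order, that is, from the inside out. An inner move does not affect $\varpi_l$ or the Jacobian of an outer move. Let $H(A)$ be the resulting increment of $\log\mathsf P$ plus the logarithms of the Jacobians. Let $\tilde H(A)$ be the increment of $M(F_u)$ when, in addition, $u$ is replaced by $u+|A|$. Iterating \eqref{cover} gives
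\begin{equation}\label{shift}
\begin{gathered}
\langle\Phi_{u+|A|}\rangle=\langle1_\Omega\,\Phi_u\,\Theta_A\rangle+O(e^{-N^c}),\\
\Theta_A=\int e^{H(A)+\tilde H(A)}\prod_{l\in A}d\varpi_l .
\end{gathered}
\end{equation}
Indeed, the moves change the counting function by a bounded amount apart from a bounded displacement. So the configurations $x'$ that are lost all have discrepancy above $\frac12N^{5/6}$, and \eqref{poly} applies. The same identity holds with $\Phi=1$ and $\tilde H=0$.

Step 2: one move. Let $\xi_l=\int e^{H(\{l\})}d\varpi_l$. We claim that for any given $p$, if $L$ is large enough,
\begin{equation}\label{xi}
\|1_\Omega\,\xi_l\|_p\le C .
\end{equation}
Fix $s$ and take $v^{-1}(s)$ and $v^{-1}(t_l^+)$ as the bulk centres. In the original coordinate, $T_l$ is a map $T=\mathrm{id}+\psi/N$. It satisfies \eqref{psibound}, and hence \eqref{kernel}, with constants independent of $L$. Put
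\[
\mathcal E(M,M')=\iint_{x\ne x'}\log(N|x-x'|)\,dM(x)\,dM'(x').
\]
The density \eqref{density} is proportional to $\exp(\frac\beta2\mathcal E(M,M)-\frac{\beta N}2\sum_i\Veff(x_i))$, and the move does not change the second term. By \eqref{defect}, the increment of $\mathcal E(M,M)$ is
\[
M^{\otimes2}(K)-\sum_i\log T'(x_i)+2M(U_\varsigma\circ T)+\mathcal E(\varsigma,\varsigma),
\]
where $U_\varsigma(x)=\mathcal E(\delta_x,\varsigma)$.

Both parts of $\varsigma$ are neutral. So $\mathcal E(\varsigma,\varsigma)=O(1)$, and $U_\varsigma\circ T\prec1/\nn$ outside windows of size $CL$. In these windows $U_\varsigma\circ T$ has bounded $N\mu$-integral. At the particles there it is at most $C_L+\log(4\cN+4)$, by the choice of $\pi_l$. The sum of the $\log T'(x_i)$ and all Jacobian terms are $O(1+\cN)$. Hence
\[
H(\{l\})\le CX^2+C_L\big(1+X+\cN\log(2+\cN)\big).
\]
On $\Omega$, the measure $\varpi_l$ is at most $C\,ds/b$ for each of at most $\cN$ choices of $y$. Now \eqref{xi} follows from Lemmas \ref{lemX} and \ref{lemsing} and Minkowski's inequality in $s$.

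Step 3: several moves. Let $H_B=\sum_{A\subset B}(-1)^{|B\setminus A|}H(A)$, and define $\tilde H_B$ in the same way. We claim that, on $\Omega$,
\begin{equation}\label{mixed}
|H_B|\le CR^{-|B|}\quad(|B|\ge2),\qquad|\tilde H_B|\le CR^{-|B|}\quad(|B|\ge1).
\end{equation}
The Jacobian terms are additive in $A$, so they drop out. A particle that is not transferred ends at $v+\sum_{l\in A}(T_lv-v)$, which is affine in the indicator of $A$. The same holds for the particle transferred by move $l$, once we specify whether $l\in A$.

The part of $\log\mathsf P$ that changes is a sum of terms $\beta\log|v_i-v_{i'}|$ and of $O(N^2)$ smooth terms. The derivatives of order $p\ge1$ of the smooth terms in the moving variables are $O(N^{-p})$. A difference $v_i-v_{i'}$ depends on two distinct moves only if it is at least $b/4$ in absolute value. So a pair that contains $k\in\{0,1,2\}$ transferred particles contributes $O(b^{k-|B|})$ when $|B|\ge3$. There are $O(N^{2-k})$ such pairs. Thus, for $|B|\ge3$,
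\[
H_B=O(N^2b^{-|B|})=O(R^{-|B|}).
\]
Similarly, $M(F_u)$ is a sum of terms $\alpha_k\log(u+s_k-v_i)$ and of $O(N)$ smooth terms. The former depend on $A$ only if $|v_i-u|\ge cN$. Thus $\tilde H_B=O(N^{1-|B|})$ for $|B|\ge2$.

The two remaining cases use neutrality. By \eqref{defect},
\[
\tilde H_{\{l\}}=M(F_{u+1}\circ T_l-F_u)+\varsigma(F_{u+1}).
\]
The singularities cancel in $F_{u+1}\circ T_l-F_u$, which has total variation $O(1/N)$. So the first term is $O(N^{-1/6})$ on $\Omega$. The second is $O(1/N)$.

Finally let $B=\{l,l'\}$ with $l<l'$. Consider the increment of $\log\mathsf P$ under move $l'$, as a function of the particles within $b/4$ of $[t_l^-,t_l^+]$. These are all translated by one. So, up to a constant, the increment is
\[
\sum_ih_1(v_i)+\sum_{i,i'}h_2(v_i,v_{i'}),
\]
with $h_1^{(p)}=O(Nb^{-1-p})$ for $p=1,2$, and with derivatives of $h_2$ of order $p$ that are $O(N^{-1-p})$. Consequently $H_B$ is the increment under move $l$ of a linear statistic $\sum_ih(v_i)$. The function $h$ is $h_1$ plus the integral of $h_2$ against the old and new configurations, and it obeys the same bounds as $h_1$. By \eqref{defect},
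\begin{align*}
|H_B|=|M(h\circ T_l-h)+\varsigma(h)|&\le CN^{5/6}\big(\|h'\|_\infty+N\|h''\|_\infty\big)\\
&\le CN^{-1/6}R^3\le CR^{-2}.
\end{align*}
This proves \eqref{mixed}.

Step 4: averaging over the sites. We work on $\Omega$. Write
\[
e^{H(A)+\tilde H(A)}=\prod_{l\in A}e^{H(\{l\})}\prod_{\emptyset\ne B\subset A}(1+w_B).
\]
By \eqref{mixed}, $|w_B|\le CR^{-|B|}$, and $w_B$ involves only the parameters of the moves in $B$. Expand the second product, and group the terms by the union $A'$ of the sets that occur. This gives
\[
\Theta_A=\sum_{A'\subset A}\Gamma_{A'}\prod_{l\in A\setminus A'}\xi_l,\qquad\Gamma_\emptyset=1,\qquad|\Gamma_{A'}|\le CR^{-|A'|}\prod_{l\in A'}\xi_l,
\]
where $\Gamma_{A'}$ does not depend on $A$. Therefore
\[
\mathcal S_m:=\frac{m!}{R^m}\sum_{|B|=m}\sum_{A\subset B}(-1)^{|B\setminus A|}\Theta_A=\frac{m!}{R^m}\sum_{|B|=m}\sum_{A'\subset B}\Gamma_{A'}\prod_{l\in B\setminus A'}(\xi_l-1).
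\]
Put
\[
Z=\frac1R\sum_l(\xi_l-1),\qquad Y=R^{-1/2}\Big(1+\frac1R\sum_l\xi_l^2\Big)^{1/2}.
\]
For fixed $A'$, the sum over $B$ is an elementary symmetric polynomial in the numbers $\xi_l-1$, $l\notin A'$. Their first power sum is $R(Z+O(Y))$. Their $k$th power sum is $O((RY)^k)$ for $k\ge2$. Also $\sum_{|A'|=k}|\Gamma_{A'}|\le C(RY)^k$. By Newton's identities,
\begin{equation}\label{newton}
\mathcal S_m=Z^m+O\Big(\sum_{k=1}^mY^k|Z|^{m-k}\Big).
\end{equation}

Fix an even integer $p\ge mq'/(q'-1)$, and choose $L$ so that \eqref{xi} holds. Then $\|1_\Omega Y\|_p\le CR^{-1/2}$. First take $\Phi=1$ and $\tilde H=0$, with $p$ in place of $m$. By \eqref{shift}, $\langle1_\Omega\mathcal S_p\rangle=O(e^{-N^c})$. Since $Z^p\ge0$, \eqref{newton} and H\"older's inequality give $\|1_\Omega Z\|_p\le CR^{-1/2}$.

Now return to $\Phi_u$; the variables $Y$ and $Z$ are the same. By \eqref{shift},
\[
\frac{m!}{R^m}\binom Rm\,\Delta_j^m\langle\Phi_u\rangle=\langle1_\Omega\Phi_u\mathcal S_m\rangle+O(e^{-N^c}).
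\]
By \eqref{poly} and \eqref{newton}, the right side is $O(N^{C_0}R^{-m/2})$.
\end{proof}

\section{Scaling limits}\label{seclim}

\subsection{The sum over representations}

\begin{proof}[Proof of Theorem \ref{thmain}]
We may assume that $|\Re\nu_j|\le1$ for all $j\ge1$. To obtain uniformity and continuity, we argue along convergent sequences of $E_j$ and $s_k$. Take $u_j=v(E_j)$. Then $E_j+\ell_js_k=v^{-1}(u_j+s_k+O(1/N))$, and this change preserves the sides and the bounds on the profiles. So we are in the setting of Section \ref{secmeth}.

Fix a large $A$, and then $m$ large. Let $\gamma_0$ be a polynomial times $e^{-t^2}$, with integral $1$ and vanishing moments of orders $1,\dots,m-1$. Put $\gamma(t)=(\log N)^{-2}\gamma_0(t/\log^2N)$ and $t_*=\lfloor N^{3/4}\rfloor+\frac12$. By Poisson summation, for $p<m$, the sum of $t^p\gamma(t)$ over the integers $|t|<t_*$ is $\delta_{p0}$, up to an error smaller than any power of $N$.

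By Proposition \ref{propgap} and Newton's interpolation formula, $f_N(u+t)$ is, in each integer variable $t_j$, a polynomial of degree less than $m$ plus $O((1+|t_j|)^mN^{C_0-m/60})$. Treating the variables one at a time, we get
\begin{equation}\label{sample}
f_N(u)=\sum_{t\in\mathbb Z^J,\ |t_j|<t_*}f_N(u+t)\prod_j\gamma(t_j)+O(N^{-A}).
\end{equation}

Let $\mathcal J_\kappa$ be the segment $|\Re t_j|\le t_*$, $\Im t_j=\frac{\Re\nu_j+2\kappa}{\pi\beta}\log N$. The segment $\mathcal J_1$ lies above the real axis and $\mathcal J_{-1}$ lies below it, at distance at least $(\log N)/(\pi\beta)$. For holomorphic $h$, the residue theorem gives
\[
\sum_{|t|<t_*}h(t)=\int_{\mathcal J_0}h(t)\,dt+\sum_\pm\int_{\mathcal J_{\pm1}}\frac{h(t)\,e^{\pm2\pi it}}{1-e^{\pm2\pi it}}\,dt+\text{integrals over }\Re t=\pm t_* .
\]
Apply this in each variable of \eqref{sample}. On the vertical sides $|\gamma|\le e^{-N^{4/3}}$, so by \eqref{crude} they are negligible. On $\mathcal J_{\pm1}$ the denominators tend to $1$.

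There remain $3^J$ integrals, indexed by $\kappa\in\{-1,0,1\}^J$. On the corresponding product of segments, Proposition \ref{propline} applies to the clusters $\cC_j^{[\kappa_j]}$. It gives, uniformly,
\[
f_N(u+t)\,e^{2\pi i\kappa\cdot(u+t)}=\cA_N^{[\kappa]}\Big(\Ls(\cC_0)\prod_j\Lambda(\cC_j^{[\kappa_j]})+o(1)\Big).
\]
On each segment $\int|\gamma|\le C$ and $\int\gamma\to1$. Multiplying by $e^{-i\pi\nu\cdot u}$, we obtain the asserted formula with the sum over $\{-1,0,1\}^J$ and an additional error $O(N^{-A}|e^{-i\pi\nu\cdot u}|)$.

By \eqref{defA}, $|\cA_N^{[\kappa]}|$ is of order $N^{C-\sum_j(\Re\nu_j+2\kappa_j)^2/(2\beta)}$, with $C$ independent of $\kappa$. So the additional error, and every term in which some $|\Re\nu_j+2\kappa_j|>1$, is $o(\cG_N^{[0]})$.
\end{proof}

\subsection{The Fisher--Hartwig constant}

\begin{proof}[Proof of Corollary \ref{corFH}]
We must show that $\Lambda=C_\beta(\alpha^+,\alpha^-)$ for the cluster $\{(0,\pm1,\alpha^\pm)\}$. To do so, we run the proof of Proposition \ref{propline} for this one cluster in the circular ensemble.

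Thus $x\in\R/2\pi\mathbb Z$, $V=g=0$, $d\mu=dx/2\pi$ and $\ell=2\pi/N$. There is no edge, no cutoff $\chi$ and no outlier. We replace $\psi[x,y]$, $K$ and $\log(z-x)$ respectively by
\[
\frac{\psi(x)-\psi(y)}2\cot\frac{x-y}2,\qquad\log\frac{\sin((Tx-Ty)/2)}{\sin((x-y)/2)},\qquad\log(1-e^{i\varepsilon(z-x)}).
\]
Then $\Xi e^{inx}=-\frac i2\operatorname{sgn}(n)e^{inx}$. The second-order term of $K$ gives
\[
Q(\psi,\psi)=\iint\frac{(\psi(x)-\psi(y))^2}{8\sin^2((x-y)/2)}\,d\mu\,d\mu=\mu(\psi(\Xi\psi)'),
\]
as in \eqref{Qform}.

In Lemma \ref{lemlocal} take $\psi=\frac12\cot\frac{z-x}2$ and $m=M(\psi)$. Then $\psi[x,y]=\psi(x)\psi(y)+\frac14$ and $\Xi\psi=\frac i2\psi-\frac14$. So the proof applies with $g_z$ constant and $D=iN/2-\sum_i\psi(x_i)$, for which $\Im D\ge N/2+c\eta\Sigma$. Lemmas \ref{lemX} and \ref{lemsing} follow as before. The rescaled points converge to $\mathrm{Sine}_\beta$, by \cite{KS} and the identification of the limit in \cite{Na}. This replaces Lemma \ref{lempp}.

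The operator $\cR$ multiplies $\log(1-e^{i\varepsilon(z-x)})$ by $-2i\varepsilon$. So $\tilde\psi$ obeys \eqref{psibound} and has the same local limit as on the line. The three replacements change neither the bounds nor the local limits in Steps 2 and 3. Hence these steps produce the same number $\Lambda$. In Step 3 we now have $\mathfrak g=W=0$ and $\mathfrak m=0$, so \eqref{det3} vanishes, and
\[
\tfrac1{2\beta}(\tilde F,\tilde F)=-\tfrac2\beta\alpha^+\alpha^-\log(1-e^{-2\ell}),\qquad1-e^{-2\ell}\sim4\pi/N .
\]
The factor $4\pi$ is the one found on the line, so the amplitude is $N^{2\alpha^+\alpha^-/\beta}$.

By rotation invariance, the average does not depend on $u$. Therefore
\[
\Lambda=\lim_{N\to\infty}N^{-2\alpha^+\alpha^-/\beta}\Big\langle\prod_i(1-e^{-ix_i})^{\alpha^+}(1-e^{ix_i})^{\alpha^-}\Big\rangle_{\mathrm{C}\beta\mathrm E}.
\]
By the Morris integral \cite[Chapter 4]{Fo}, the last average is the product in \eqref{defC} whenever $\Re(\alpha^++\alpha^-)>-1$.
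\end{proof}

\subsection{Integer powers and correlation functions}

\begin{proof}[Proof of Theorems \ref{thsoft} and \ref{thbulk}]
Apply Theorem \ref{thmain} with $g=0$ and all $\alpha_k=1$. Formula \eqref{defG} reduces to the stated normalizations. Since $\Ls$ and $\Lambda$ do not depend on $V$, we may identify them in the Hermite ensemble. After the dilation by $\sqrt{2N}$, \cite[Theorem 1.1]{DL} is Theorem \ref{thsoft} for $r=r_*=2$. This determines $\Ls$.

In the bulk, let $\Lambda_p(s)$ be the coefficient with $\alpha^+=p$, and put
\begin{align*}
\mathcal F_p(s)&=e^{-i\pi\sum s_k}\,{}_1F_1^{(\beta/2)}\big(\tfrac{2(n-p)}\beta;\tfrac{2n}\beta;2i\pi s\big)\\
&={}_0\mathcal F_0^{(\beta/2)}\big(i\pi s;1^{n-p},(-1)^p\big).
\end{align*}
The equality of the two forms, and the rule $\mathcal F_p(s+t)=e^{-i\pi(2p-n)t}\mathcal F_p(s)$, are proved in \cite[Section 2.3]{DL}. By \cite[Theorem 1.2 and Section 4.1]{DL}, the Hermite average divided by $|\cG_{N,p}|$ is, up to $o(1)$, a linear combination of the $\mathcal F_p$ with $|2p-n|\le1$. The coefficients are bounded and do not depend on $s$.

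For even $n$ it follows that $\Lambda_p$ is a multiple of $\mathcal F_p$. For odd $n$ take $E=0$. The ratio of the two factors $\cG_{N,p}$ is then a constant times $(-1)^N$, so each $\Lambda_p$ lies in the span of the two $\mathcal F_p$. In Proposition \ref{propline}, the replacement $(u,s)\mapsto(u-t,s+t)$ does not change $\varphi_N$. So $\Lambda_p$ obeys the same translation rule as $\mathcal F_p$, and is again a multiple of it. In both cases the multiple is $\Lambda_p(0)=C_\beta(p,n-p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corR}]
Up to a factor that does not depend on $y$, the function $R_{k,N}(y)$ equals
\[
\prod_{l<l'}|y_l-y_{l'}|^\beta\,\Big\langle e^{-\frac{\beta k}2M(V)}\prod_le^{-\beta NV(y_l)/2}|P_{N-k}(y_l)|^\beta\Big\rangle ,
\]
where the average is \eqref{density} with $N-k$ in place of $N$. Apply Theorem \ref{thmain} with $g=-\beta kV/2$ and $\nu=0$. In the bulk, the rescaled function becomes
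\[
b_{k,N}\prod_{l<l'}|s_l-s_{l'}|^\beta\,\big(\Lambda(\cC_s)+o(1)\big),
\]
locally uniformly, where $\Lambda(\cC_s)$ is continuous and positive. By Lemmas \ref{lemsing} and \ref{lempp}, it also converges vaguely to the $k$th factorial moment measure of $\mathrm{Sine}_\beta$, which is locally finite and nonzero. Hence $b_{k,N}$ has a positive limit that depends only on $k$ and $\beta$. The argument at the edge is identical.
\end{proof}

\subsection{The hard edge}

\begin{proof}[Proof of Theorem \ref{thhard}]
We repeat Section \ref{secest} and Steps 1--3 of Proposition \ref{propline} with the single centre $-1$. The changes are as follows.

All fields $\psi$ must vanish at $-1$. The fields $\cR f$ do, because $r$ has a pole there, and \eqref{pv}--\eqref{Qform} remain valid apart from the formula for $\mathfrak m$, which we do not need. The weight adds $\lambda\sum_iK(x_i,-1)$ to $\cH_\psi$, and a multiple of $\sum_i\psi[x_i,-1]$ to \eqref{loop}. The proof of Lemma \ref{lemmacro} is unchanged, since $\int\log|x-y+i\epsilon|\,d\mu(y)=U(x)+O(\sqrt\epsilon)$.

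In Lemma \ref{lemlocal} take $\psi=\chi\,((z-\cdot)^{-1}-(1+z)^{-1})$. Then $h$ and $g_z$ are larger by a factor $|1+z|^{-1}$. This is compensated by
\[
|D|\ge\tfrac N2|\Im W|\ge cN\eta\,|1+z|^{-3/2}.
\]
The new term of \eqref{loop} is at most $C(|D|+N|1+z|^{-1/2})/|1+z|\le C|D|/\eta$, which is the bound used for $\Sigma$. So the local law holds.

Put $d=\min(1,|1+x|+L\ell)$ and $\nn=N\sqrt d$. Lemma \ref{lemX} follows, with $\sqrt L$ in place of $L$. So does the bound on $\cN$, which is the only part of Lemma \ref{lemsing} needed for bounded profiles.

In Step 1 of Lemma \ref{lempp}, compare with the Laguerre ensemble with the same $\lambda$, for which $V=2x+\mathrm{const}$ and $r=1/(1+x)$. Its rescaled smallest eigenvalues converge jointly in law to those of a random operator with discrete spectrum \cite{RR}. The map $\mathsf t$ is again analytic, and $\mathcal Q$ acquires the term $\lambda M(\log\mathsf t[\cdot,-1])$. Smooth fields act trivially on the limit process. So this limit does not depend on $V$.

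In Proposition \ref{propline} take $z_k=y_k=-1+\ell s_k$ and $h_j=0$, and use
\[
F=\sum_k\log(\cdot-z_k+i0),\qquad\tilde F=n\log(1+\ell+\cdot).
\]
The field $\psi$ is real. By \eqref{Rlog}, integrated along $(-\infty,-1-\ell]$, we have $\psi\prec\sqrt d$, and $\psi/(N\ell)$ is local. Hence $\psi\dd/N\prec1/\nmax$, which implies \eqref{kernel}. In the variable $s$, the measure $N\mu$ tends to $ds/(\pi\sqrt s)$.

The new term $\lambda K(\cdot,-1)$ is local and $\prec1/\nn$. Its contribution to $\mathcal L$ is $\simeq\lambda\mu(\tilde\psi[\cdot,-1])$, which does not depend on $s$. Finally, $N(\mu(F)-\frac n2V(-1))$ converges to a limit that depends only on $s$. Steps 2 and 3 therefore give
\[
\Big\langle\prod_{k}\prod_i(x_i-z_k)\Big\rangle=\mathcal B_N\big(\Lambda^{\mathrm{hard}}(s)+o(1)\big).
\]
Here $\mathcal B_N$ does not depend on $s$, the function $\Lambda^{\mathrm{hard}}$ does not depend on $V$, and $\Lambda^{\mathrm{hard}}(0)>0$. So the ratio in the theorem has a limit that does not depend on $V$. For the Laguerre ensemble, \cite[Theorem 1.3]{DL} states that this limit is ${}_0F_1^{(\beta/2)}(2(\lambda+n)/\beta;-s)$.
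\end{proof}

\appendix
\section{Special functions and constants}

The functions ${}_0F_1^{(\alpha)}$, ${}_1F_1^{(\alpha)}$ and ${}_0\mathcal F_0^{(\alpha)}$ are the hypergeometric series in Jack polynomials, normalized as in \cite[Section 2]{DL}. As in that paper,
\begin{gather*}
\mathrm{Ai}^{(\beta/2)}(s)=\frac1{(2\pi)^n}\int_{\R^n}e^{i\sum w_k^3/3}\prod_{k<l}|w_k-w_l|^{4/\beta}\,{}_0\mathcal F_0^{(\beta/2)}(s;iw)\,d^nw,\\
\Gamma_{4/\beta,n}=(2\pi)^{n/2}\prod_{j=1}^n\frac{\Gamma(1+2j/\beta)}{\Gamma(1+2/\beta)}.
\end{gather*}
For $\Re(a+b)>-1$, the Morris constant is
\begin{equation}\label{defC}
C_\beta(a,b)=\lim_{N\to\infty}N^{-2ab/\beta}\prod_{j=0}^{N-1}\frac{\Gamma(1+j\beta/2)\,\Gamma(1+a+b+j\beta/2)}{\Gamma(1+a+j\beta/2)\,\Gamma(1+b+j\beta/2)}.
\end{equation}
For $\beta=2$ it equals $G(1+a)G(1+b)/G(1+a+b)$, where $G$ is the Barnes function.

For a Chebyshev expansion $f=\sum_{n\ge0}f_n\mathsf T_n$ on $[-1,1]$, we put
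\begin{equation}\label{cheb}
\begin{gathered}
(f,h)=\frac12\sum_{n\ge1}nf_nh_n,\\
\mathfrak m(f)=c_\beta\Big(\frac{f(1)+f(-1)}2-f_0-(\log r,f)\Big),
\end{gathered}
\end{equation}
and $r_*=\exp((\log r)_0)$.

Write $E_j=\cos\theta_j$ with $0\le\theta_j<\pi$. For $k\in\cC_j$ let $\zeta_k=e^{-i\varepsilon_k\theta_j}$. Define
\[
D_{kl}=\begin{cases}
(2\pi N\rho(E_j)\sin\theta_j)^{-1}&\text{if }k,l\in\cC_j,\ j\ge1,\ \varepsilon_k\ne\varepsilon_l,\\
(r(1)N/2)^{-1/3}&\text{if }k,l\in\cC_0,\\
1-\zeta_k\zeta_l&\text{otherwise.}
\end{cases}
\]
With principal branches, and with the last product over all ordered pairs including $k=l$,
\begin{multline}\label{defA}
\cA_N=\exp\Big\{\mathfrak m(g)+\frac{(g,g)}{2\beta}+\sum_k\alpha_k\sum_{n\ge1}\Big(c_\beta(\log r)_n-\frac{g_n}\beta\Big)\zeta_k^n\Big\}\\
\times\prod_kD_{kk}^{c_\beta\alpha_k}\prod_{k,l}D_{kl}^{-\alpha_k\alpha_l/\beta},
\end{multline}
and
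\begin{equation}\label{defG}
\cG_N=\cA_N\exp\Big\{i\pi N\sum_{j\ge1}\nu_j\,\mu([E_j,1])\Big\}.
\end{equation}
These depend on the clusters only through the numbers $\alpha_j^\pm$.

\end{document}
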